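\documentclass[10pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\setenumerate{label=\textup{(}\roman*\textup{)}}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\err}{\operatorname{err}}

\title[A logarithmic threshold in the Heisenberg group]{Trees and a logarithmic threshold for H\"older maps to the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Z\"ust showed that an $\alpha$-H\"older map from a simply connected manifold to the Heisenberg group factors through a tree if $\alpha > 2/3$. Wenger and Young showed that this fails for every $\alpha < 2/3$.

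We prove that factorization holds at $\alpha = 2/3$, and that the transition occurs at a power of a logarithm beyond this. Maps with modulus of continuity $t^{2/3} (\log 1/t)^{\beta}$ factor through a tree when $\beta$ is a small positive constant, and need not do so when $\beta$ is a large one.

The first statement rests on a Kakeya-type estimate for the front projection of the map. The second comes from a way of subdividing loops whose losses do not accumulate.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Gromov \cite[0.5.C]{gromov} asked for a description of the H\"older maps into a Carnot--Carath\'eodory space. The basic case is that of the Heisenberg group $\HH$, which is $\RR^3$ with the product
\[
  (x,y,z)(x',y',z') = (x+x',\, y+y',\, z+z'+xy')
\]
and with the Carnot--Carath\'eodory metric $d$ defined by the orthonormal fields $\partial_x$ and $\partial_y + x\partial_z$. Up to absolute constants,
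\begin{equation}
  \label{eq:metric}
  d\big((x,y,z),(x',y',z')\big) \asymp |x'-x| + |y'-y| + |z'-z-x(y'-y)|^{1/2} .
\end{equation}
Every smooth map into $\HH$ is locally $1/2$-H\"older. For larger exponents the following is known, part (i) being due to Z\"ust \cite{zust} and part (ii) to Wenger and Young \cite{wy}.

\begin{theorem}
  \label{thm:known}
  Let $X$ be a compact, simply connected Riemannian manifold, possibly with boundary.
  \begin{enumerate}
    \item If $\alpha > 2/3$, every $\alpha$-H\"older map $X \to \HH$ factors through a tree.
    \item If $\alpha < 2/3$, some $\alpha$-H\"older map from the disc to $\HH$ does not factor through a tree.
  \end{enumerate}
\end{theorem}

Here a \emph{tree} is a compact, connected, locally connected metric space containing no simple closed curve. A map $F$ \emph{factors through} the tree $T$ if $F = \bar F \circ \psi$ for continuous maps $\psi \colon X \to T$ and $\bar F \colon T \to \HH$. Further background can be found in \cite{hms,ldz}.

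Theorem \ref{thm:known} does not decide the exponent $2/3$ itself. To see where the change of behaviour takes place, we need a finer scale than that of H\"older exponents.

\begin{definition}
  \label{def:modulus}
  For $\beta \ge 0$ put $\omega_\beta(t) = t^{2/3} \big(\log(e + 1/t)\big)^\beta$. A map $F \colon X \to \HH$ is \emph{$\omega_\beta$-continuous} if there is a constant $C$ such that $d(F(p),F(p')) \le C \omega_\beta(d_X(p,p'))$ for all $p \ne p'$.
\end{definition}

Thus $\omega_0$-continuous means $2/3$-H\"older, and for any $\beta$ an $\omega_\beta$-continuous map is $\alpha$-H\"older for all $\alpha < 2/3$ at once. Our result strengthens both parts of Theorem \ref{thm:known}.

\begin{theorem}[Main theorem]
  \label{thm:main}
  Let $X$ be as in Theorem \ref{thm:known}.
  \begin{enumerate}
    \item If $0 \le \beta \le 1/1000$, every $\omega_\beta$-continuous map $X \to \HH$ factors through a tree.
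    \item There are a constant $B$ and an $\omega_B$-continuous map from the disc to $\HH$ which does not factor through a tree.
  \end{enumerate}
\end{theorem}

So there is a critical power of the logarithm, and it is neither zero nor infinite. We do not determine its value.

\begin{remark}
  The map $\bar F$ constructed in part (i) is not constant on any arc. One can therefore metrize $T$ by $d_T(a,b) = \diam \bar F([a,b])$, where $[a,b]$ is the arc from $a$ to $b$. Then $\bar F$ is $1$-Lipschitz. Also $\psi$ is $\omega_\beta$-continuous, because the image of a shortest path from $p$ to $p'$ contains $[\psi(p),\psi(p')]$.
\end{remark}

To explain the difficulty in (i), we recall where the number $2/3$ comes from in \cite{zust}. Let $Q = [0,1]^2$, let $F = (x,y,z) \colon Q \to \HH$ be $\alpha$-H\"older with $\alpha > 1/2$, and put $f = (x,y)$. For a square $S \subseteq Q$, let $w_S(\xi)$ be the winding number of $f|_{\partial S}$ about $\xi \in \RR^2$. This function has integral zero, so the first quantity of interest is its \emph{moment}
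\[
  M(S) = \int_{\RR^2} \xi\, w_S(\xi)\, d\xi \in \RR^2 .
\]
The moment is additive under subdivision, and is $O(r^{3\alpha})$ on a square of side $r$. For $\alpha > 2/3$ it must therefore vanish. At $\alpha = 2/3$ this argument shows only that $M$ has a bounded density, and for $\omega_\beta$ with $\beta > 0$ it does not even show that $M$ is a measure. The same exponent arises for isometric immersions \cite{cds}, where borderline spaces with some built-in smallness have been treated in \cite{dlp,lps}.

We show instead that a non-zero moment cannot be shared evenly among the subsquares. Part (i) then follows by a martingale argument.

\begin{theorem}
  \label{thm:moment}
  Let $\alpha = 33/50$, and suppose that $F \colon Q \to \HH$ satisfies $d(F(p),F(p')) \le |p-p'|^\alpha$. Let $\rho = 2^{-k}$ for an integer $k \ge 1$, and let $r = \rho^7$. Then
  \[
    |M(Q)| \ll \rho^{1/50} + \rho^{-2} \sum_q \big| M(q) - r^2 M(Q) \big| ,
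  \]
  where $q$ runs over the dyadic subsquares of side $r$, and the implied constant is absolute.
\end{theorem}

From now on $\alpha = 33/50$. Part (ii) of Theorem \ref{thm:main} is independent of the rest, and is proved in Section \ref{sec:example}.

\section{Deduction of Theorem \ref{thm:main}(i)}
\label{sec:deduction}

Integrals along curves are Young integrals \cite{young}. If $u,v$ are $\alpha$-H\"older on $[0,1]$, then $\int u\,dv$ exists as a limit of Riemann sums, and
\begin{equation}
  \label{eq:young}
  \Big| \int u\,dv \Big| \ll [u]_\alpha [v]_\alpha \qquad \text{if } v(0) = v(1) ,
\end{equation}
where $[\,\cdot\,]_\alpha$ is the H\"older seminorm. Since $2\alpha > 1$, it follows from \eqref{eq:metric} that $dz = x\,dy$ along any $\alpha$-H\"older curve in $\HH$.

We need two lemmas. The first is known (see \cite{dli,olbermann,zust}), and we include its short proof.

\begin{lemma}
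  \label{lem:winding}
  Let $\gamma \colon [0,1] \to \RR^2$ be a closed curve with $[\gamma]_\alpha \le D$. Its winding number $w$ is defined almost everywhere, vanishes outside the disc of radius $D$ about $\gamma(0)$, and satisfies $\|w\|_{5/4} \ll D^{8/5}$ and $\|w\|_1 \ll D^2$. For smooth $\phi \colon \RR^2 \to \RR$,
  \[
    \int_\gamma \phi\,dy = \int_{\RR^2} \phi_x\, w .
  \]
\end{lemma}

\begin{proof}
  The image of $\gamma$ has dimension at most $1/\alpha < 2$, so is null. Let $w_j$ be the winding number of the polygon with vertices $\gamma(i2^{-j})$; then $w_j \to w$ off this image. The difference $w_{j+1} - w_j$ is a signed sum of the indicator functions of $2^j$ triangles, each of area $O(D^2 2^{-2\alpha j})$. Hence
  \[
    \|w_{j+1} - w_j\|_{5/4} \ll D^{8/5}\, 2^{(1 - 8\alpha/5) j} ,
  \]
  which is summable. This gives the first bound, and the second follows by H\"older's inequality. The identity is the limit of Green's formula for the polygons.
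\end{proof}

In particular, for an $\alpha$-H\"older map $F \colon Q \to \HH$ we have $\int w_S = \int_{\partial S} x\,dy = \int_{\partial S} dz = 0$. It follows that $M(S)$ is unchanged by left translation of $F$, and that
\begin{equation}
  \label{eq:moment-bound}
  |M(S)| \ll D^3
\end{equation}
whenever $f|_{\partial S}$, parametrized by $[0,1]$, has H\"older seminorm at most $D$. The dilation $(x,y,z) \mapsto (\lambda x, \lambda y, \lambda^2 z)$ multiplies distances by $\lambda$ and moments by $\lambda^3$.

The second lemma converts the vanishing of winding numbers into a tree. Criteria of this kind appear in \cite{zust}. The proof below uses the relation between dimension and stable values, for which compare \cite{bk}.

\begin{lemma}
  \label{lem:tree}
  Let $F = (f,z) \colon X \to \HH$ be $\alpha$-H\"older. Suppose that, for each Lipschitz loop $\gamma$ in $X$, the curve $f \circ \gamma$ has winding number zero about every point off its image. Then $F$ factors through a tree.
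\end{lemma}

\begin{proof}
  Let $T$ be the space of connected components of fibres of $f$, and write $f = g \circ \psi$ where $\psi \colon X \to T$ is the quotient map. By the monotone--light factorization theorem \cite{whyburn}, $T$ is compact and metrizable and the fibres of $g$ are totally disconnected. As a continuous image of $X$, it is also connected and locally connected. Fix a metric on $T$.

  For $\xi \in \RR^2$, the hypothesis gives a continuous real-valued argument of $f - \xi$ on $X \setminus f^{-1}(\xi)$. This is constant on the fibres of $\psi$, as they are connected, so it descends to a continuous argument $\theta_\xi$ of $g - \xi$. In the same way, since $X$ is simply connected, every continuous map $T \to S^1$ lifts to $\RR$.

  We claim that $\dim T \le 1$. Given $\eps > 0$, compactness provides $\delta > 0$ such that any connected $U \subseteq T$ with $\diam g(U) \le \delta$ has $\diam U \le \eps$. Take a square grid of mesh $\delta/10$ in the plane. For each closed square $R$ of the grid, with centre $\xi$, extend $\theta_\xi|_{g^{-1}(\partial R)}$ to a continuous real function on $g^{-1}(R)$. Send each point of $g^{-1}(R)$ to the point of $\partial R$ having that argument about $\xi$. These maps agree with $g$ over the grid lines. They therefore combine to a continuous map $g'$ from $T$ to the grid lines, with $|g' - g| \le \delta/4$.

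  Cover the grid lines by relatively open sets of diameter at most $\delta/2$, no three of which meet. The components of their preimages under $g'$ form an open cover of $T$ by sets of diameter at most $\eps$, no three of which meet. This proves the claim.

  In a compact metric space of dimension at most $1$, any map from a closed subset to $S^1$ extends to the whole space \cite[Chapter VI]{hw}. If $T$ contained a simple closed curve, a homeomorphism from that curve to $S^1$ would thus extend to $T$ and lift to $\RR$, which is absurd. So $T$ is a tree.

  It remains to check that $z(p) = z(p')$ whenever $\psi(p) = \psi(p')$. Join $p$ to $p'$ by a Lipschitz path $\gamma$, and let $\xi$ be a point off the closed curve $f \circ \gamma$. Let $V$ be an open disc about $f(p)$ which misses $\xi$. The points $p,p'$ lie in one component of $f^{-1}(V)$, so we can close up $\gamma$ by a Lipschitz path in $f^{-1}(V)$. This does not alter the winding number about $\xi$, which is therefore zero. By Lemma \ref{lem:winding}, $z(p') - z(p) = \int_\gamma x\,dy = 0$.
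\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i) assuming Theorem \ref{thm:moment}]
  We may take $\beta = 1/1000$. Every Lipschitz loop in $X$ bounds a Lipschitz map $Q \to X$. So by Lemma \ref{lem:tree} it is enough to show that $w_Q = 0$ for each $\omega_\beta$-continuous $F \colon Q \to \HH$. Implied constants in this proof may depend on $F$.

  Let $e_j \colon Q \to \RR^2$ be equal to $M(S)/|S|$ on each dyadic square $S$ of side $2^{-j}$. Since $M$ is additive, $(e_j)$ is a martingale. Take a large integer $k$ and put
  \[
    \rho = 2^{-k}, \qquad J = 7k \cdot 2^{5k} .
  \]
  For $0 \le j \le J$ and $0 < t \le 2$ we have $\omega_\beta(2^{-j} t) \ll 2^{-2j/3} J^\beta t^\alpha$. Hence the restriction of $F$ to a dyadic square $S$ of side $2^{-j}$, reparametrized by $Q$, is $\alpha$-H\"older with constant $O(2^{-2j/3} J^\beta)$.

  This has two consequences. First, \eqref{eq:moment-bound} gives $\|e_J\|_\infty \ll J^{3\beta}$. Second, after a dilation we may apply Theorem \ref{thm:moment} on $S$, obtaining
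  \[
    |M(S)| \ll J^{3\beta} \rho^{1/50} |S| + \rho^{-2} \int_S |e_{j+7k} - e_j| .
  \]
  Summing over $S$,
  \[
    |M(Q)| \ll J^{3\beta} \rho^{1/50} + \rho^{-2} \|e_{j+7k} - e_j\|_2 .
  \]
  The $2^{5k}$ differences $e_{j+7k} - e_j$ with $j = 0, 7k, \dots, J - 7k$ are orthogonal, so one of them has norm $O(J^{3\beta} \rho^{5/2})$. For this $j$ we get
  \[
    |M(Q)| \ll J^{3\beta} \rho^{1/50} \ll k^{3\beta}\, 2^{(0.015 - 0.02)k} .
  \]
  Letting $k \to \infty$ shows that $M(Q) = 0$. The same argument applies to every subsquare of $Q$.

  Finally let $h \colon \RR^2 \to \RR$ be smooth, and cut $Q$ into squares $q$ of side $r$. Each $w_q$ is orthogonal to all affine functions, so Lemma \ref{lem:winding} and Taylor's theorem give $\int h\, w_q = O_h(r^{4\alpha})$. Thus $\int h\, w_Q = O_h(r^{4\alpha - 2})$, which tends to zero with $r$. So $w_Q$ vanishes almost everywhere. Being locally constant, it vanishes everywhere off $f(\partial Q)$.
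\end{proof}

\section{The proof of Theorem \ref{thm:moment}}
\label{sec:moment}

We study the \emph{front projection} $(y,z)$ of $F$. By \eqref{eq:metric}, it sends a small square into a thin tube whose slope is the local value of $x$. Suppose the moment were non-zero and evenly shared. We will see that the front of $Q$ would then lie essentially inside the front of $\partial Q$, while the slopes $x$ would be well spread out. These two facts are incompatible, because tubes of different slopes have small intersection. That last observation is used much as in C\'ordoba's work on the Kakeya problem \cite{cordoba}.

Rotations of the $(x,y)$-plane lift to isometries of $\HH$. After such an isometry and a left translation, we may assume that $F(0)$ is the identity and that $M(Q) = (m,0)$ with $m \ge 0$. Everything then takes place in a fixed bounded region of $\RR^3$, and bounds on test functions refer to that region.

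\begin{lemma}
  \label{lem:taylor}
  Let $\phi(x,y,z)$ be smooth, with derivatives of order at most $3$ bounded by $K$. Let $q \subseteq Q$ be a square with side $r$ and centre $p_q$. Then
  \[
    \int_{\partial q} \phi(F)\,dy = \phi_{xx}\, M_1(q) + (\phi_{xy} + x\phi_{xz} - \phi_z)\, M_2(q) + O(K r^{4\alpha}) ,
  \]
  where $M = (M_1,M_2)$ and the coefficients are evaluated at $F(p_q)$.
\end{lemma}

\begin{proof}
  Write $F(p_q) = (x_0,y_0,z_0)$ and $\sigma = r^\alpha$, and use the coordinates
  \[
    u = x - x_0, \qquad v = y - y_0, \qquad t = z - z_0 - x_0 v .
  \]
  Along $\partial q$, parametrized by $[0,1]$, the functions $u,v$ have supremum and H\"older seminorm $O(\sigma)$. By \eqref{eq:metric}, the corresponding bound for $t$ is $O(\sigma^2)$, and $dt = u\,dv$. Expand
  \[
    \phi = c_0 + c_1 u + c_2 v + c_3 v^2 + \tfrac12 \phi_{xx} u^2 + (\phi_{xy} + x_0\phi_{xz}) uv + \phi_z t + R .
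  \]
  For $u,v = O(\sigma)$ and $t = O(\sigma^2)$, the remainder satisfies $R_u, R_v = O(K\sigma^2)$ and $R_t = O(K\sigma)$. So $R$ has H\"older seminorm $O(K\sigma^3)$ along the curve, and $\int R\,dv = O(K\sigma^4)$ by \eqref{eq:young}.

  The first four terms integrate to zero against $dv$. By Lemma \ref{lem:winding},
  \[
    \int \tfrac12 u^2\,dv = M_1(q), \qquad \int uv\,dv = M_2(q) ,
  \]
  and integration by parts gives $\int t\,dv = -\int v\,dt = -M_2(q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moment}]
  Put $\tau = \rho^\alpha$ and $s = \tau^2$. Write $A^s$ for the open $s$-neighbourhood of a planar set $A$. Let $\mu$ be the uniform probability measure on the centres $p_q$ of the dyadic squares of side $r$. For a dyadic square $S$ of side at least $\rho$, define
  \[
    \err(S) = \rho^{1/2} |S| + \rho^{-2} \sum_{q \subseteq S} \big| M(q) - r^2 M(Q) \big| .
  \]
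  This is additive in $S$, and our aim is to show that $m \ll \rho^{1/50} + \err(Q)$.

  Call $\phi$ \emph{admissible} if its derivatives of order at most $3$ are $O(s^{-3})$, and $\phi_{xx}$, $\phi_{xy}$, $\phi_{xz}$, $\phi_z$ are $O(s^{-1})$. We have $s^{-1} \le \rho^{-2}$ and $s^{-3} r^{4\alpha - 2} = \rho^{0.52}$. So summing Lemma \ref{lem:taylor} over $q \subseteq S$ gives
  \begin{equation}
    \label{eq:identity}
    m \int_S \phi_{xx}(F)\,d\mu = \int_{\partial S} \phi(F)\,dy + O(\err(S))
  \end{equation}
  for admissible $\phi$. We apply this with two kinds of test function.

  \medskip
  \emph{Step 1: the front of $Q$ is close to that of its boundary.} Let $\Gamma$ be the image of $\partial Q$ under $(y,z)$. Choose a smooth $b \colon \RR^2 \to [0,1]$ which is $0$ on $\Gamma$ and $1$ outside $\Gamma^s$, with derivatives of order $i$ of size $O(s^{-i})$. Then $\phi = \frac12 x^2 b(y,z)$ is admissible, and $\phi(F)$ vanishes on $\partial Q$. By \eqref{eq:identity},
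  \begin{equation}
    \label{eq:front}
    m\,\mu\{ p \in Q : (y(p),z(p)) \notin \Gamma^s \} \ll \err(Q) .
  \end{equation}

  \medskip
  \emph{Step 2: the map $f$ does not concentrate.} Let $S$ be a dyadic square of side $\ell \ge \rho$, and put $D = \ell^\alpha$. We claim that for any $A \subseteq f(S)$,
  \begin{equation}
    \label{eq:spread}
    m\,\mu\{ p \in S : f(p) \in A \} \ll D^3 \big( |A^s| / D^2 \big)^{1/5} + \err(S) .
  \end{equation}
  This time choose $b \colon \RR^2 \to [0,1]$ equal to $1$ on $A$ and supported in $A^s$, with the same derivative bounds as before. The function
  \[
    \phi(x,y) = \int_{-\infty}^x (x - x')\, b(x',y)\,dx'
  \]
  is admissible, and $\phi_{xx} = b$. Moreover $0 \le \phi_x(x,y) \le L(y)$, where $L(y)$ is the measure of the horizontal section of $A^s$ at height $y$. Both $A^s$ and the support of $w_S$ lie in a disc of radius $O(D)$. So $L \ll D$, and the integral of $\phi_x^5$ over this disc is $O(D^5 |A^s|)$. By Lemma \ref{lem:winding} and H\"older's inequality,
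  \[
    \Big| \int_{\partial S} \phi\,dy \Big| = \Big| \int \phi_x\, w_S \Big| \ll D |A^s|^{1/5} \cdot D^{8/5} .
  \]
  Now \eqref{eq:spread} follows from \eqref{eq:identity}.

  \medskip
  \emph{Step 3: intersecting tubes.} Take $N = 4/\rho$ equally spaced points on $\partial Q$, with images $(x_i,y_i,z_i)$ under $F$. By \eqref{eq:metric}, for a suitable absolute constant $C$ the set $\Gamma^s$ is covered by the tubes
  \[
    T_i = \big\{ (y,z) : |y - y_i| \le C\tau,\ |z - z_i - x_i(y - y_i)| \le C\tau^2 \big\} .
  \]
  Likewise, let $S$ be a dyadic square of side $\rho$, whose centre has image $(x_S,y_S,z_S)$. The front of $S$ lies in a tube $T_S$ of the same form, with slope $x_S$. If $T_S$ meets $T_i$, then $|y_S - y_i| \ll \tau$, and the values of $y$ on $T_S \cap T_i$ lie in an interval of length
  \begin{equation}
    \label{eq:tubes}
    O\left( \frac{\tau^2}{\tau + |x_S - x_i|} \right) .
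  \end{equation}
  Since the slopes are bounded, this estimate survives enlarging the interval by $s$.

  To add up these lengths, define
  \[
    G(x,y) = \sum_{i=1}^N \frac{\tau}{\tau + |x - x_i|} \left( \frac{\tau}{\tau + |y - y_i|} \right)^2 .
  \]
  This function changes by at most a constant factor over distances $O(\tau)$. Its integral over any fixed bounded region is
  \[
    O\big( N \tau^2 \log(2/\tau) \big) = O\big( \rho^{0.32} \log(2/\rho) \big) = O(\rho^{3/10}) .
  \]
  Call a dyadic square $S$ of side $\rho$ \emph{crowded} if $G(x_S,y_S) > \rho^{1/5}$.

  Let $A$ be the union of the sets $f(S)$ over all crowded $S$. Then $G \gg \rho^{1/5}$ on $A^s$, and so $|A^s| \ll \rho^{1/10}$. Applying \eqref{eq:spread} on $Q$ gives
  \begin{equation}
    \label{eq:crowded}
    m \sum_{S \text{ crowded}} \mu(S) \ll \rho^{1/50} + \err(Q) .
  \end{equation}

  Now suppose $S$ is not crowded, and let $A$ be the set of values $f(p)$ with $p \in S$ and $(y(p),z(p)) \in \Gamma^s$. The projection of $A^s$ to the $x$-axis has measure $O(\tau)$. By \eqref{eq:tubes}, its projection to the $y$-axis has measure $O(\tau G(x_S,y_S))$. Thus $|A^s| \ll \tau^2 \rho^{1/5}$, and \eqref{eq:spread} on $S$ gives
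  \begin{equation}
    \label{eq:uncrowded}
    m\,\mu\{ p \in S : (y(p),z(p)) \in \Gamma^s \} \ll \tau^3 \rho^{1/25} + \err(S) = \rho^{1/50} |S| + \err(S) .
  \end{equation}

  Sum \eqref{eq:uncrowded} over the squares which are not crowded, and add \eqref{eq:front} and \eqref{eq:crowded}. Every point in the support of $\mu$ has been counted, so $m \ll \rho^{1/50} + \err(Q)$.
\end{proof}

\section{An example}
\label{sec:example}

We now prove Theorem \ref{thm:main}(ii). We work on $Q$, which is bi-Lipschitz equivalent to the disc.

The outline is that of Wenger and Young \cite{wy}, which builds on \cite{lwy}. One subdivides a loop into loops $n$ times smaller, maps a disc with holes into a graph so that the holes are bounded by the small loops, and repeats inside each hole. In \cite{wy} there are $O(n^3)$ small loops, and a constant factor is lost at each generation. We avoid this loss by using long, thin loops, whose proportions become more extreme from one generation to the next.

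Consider words in the free group on $a,b$. Write $[u,v] = uvu^{-1}v^{-1}$ and $c = [a,b]$. Given a scale $\lambda$ and a starting point, a word traces out a path in $\HH$: the letters $a^{\pm1}$ and $b^{\pm1}$ are horizontal segments of length $\lambda$, corresponding to right multiplication by $(\pm\lambda,0,0)$ and $(0,\pm\lambda,0)$. The same path is traced at scale $\lambda/n$ by the word $w^{(n)}$ obtained from $w$ by replacing $a,b$ with $a^n,b^n$.

An \emph{$L$-strip} is a word $[t^\ell,c]$ with $t \in \{a,b\}$ and $|\ell| \le L$. Strips trace out closed paths, since $c$ represents a central element of $\HH$.

\begin{lemma}
  \label{lem:strips}
  Let $k \ge 10$ be an integer, and put $n = k^2$ and $m = k^3 - k$. If $w$ is a $k^2$-strip, then $w^{(n)}$ is equal in the free group to a product of $m^2$ conjugates of $(k+1)^2$-strips, with conjugating words of length $k^{O(1)}$.
\end{lemma}

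\begin{proof}
  We use repeatedly the identities
  \[
    [u_1u_2,v] = u_1[u_2,v]u_1^{-1}\,[u_1,v], \qquad [u,v_1v_2] = [u,v_1]\,v_1[u,v_2]v_1^{-1} .
  \]
  They express $[a^n,b^n]$ as a product of the $n^2$ words $gcg^{-1}$, where $g = a^ib^j$ and $0 \le i,j < n$. So $w^{(n)} = [t^{n\ell},[a^n,b^n]]$ is a product of $n^2$ conjugates of words
  \[
    [g^{-1}t^{n\ell}g,\, c] = [b^{-j}a^{-i}t^{n\ell}a^ib^j,\, c] .
  \]
  The first entry here consists of five powers, of total length at most $n(k^2+4)$. Cut each into as few pieces of length at most $(k+1)^2$ as possible, and expand again. The resulting number of conjugates of strips is at most
  \[
    n^2 \left( \frac{n(k^2+4)}{(k+1)^2} + 5 \right) = k^6 \left( 1 - \frac{2k-3}{(k+1)^2} + \frac{5}{k^2} \right) \le k^6 \left( 1 - \frac{2}{k^2} \right) \le m^2 .
  \]
  We make the number exactly $m^2$ by adding strips with $\ell = 0$. All the conjugating words have length $O(n^3)$.
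\end{proof}

Say that a map on the boundary of a square \emph{reads} a word if it is constant on the bottom side, and traces that word at constant speed anticlockwise along the other three sides. Let $P_k$ be obtained by cutting $Q$ into $m \times m$ equal cells, where $m = k^3 - k$, and removing from each cell the concentric open square of side $k^{-3}$. The margin around each hole has width at least $k^{-5}/2$.

\begin{lemma}
  \label{lem:holes}
  Let $k \ge 10$. A map $\partial Q \to \HH$ which reads a $k^2$-strip at scale $\lambda$ extends to a $k^{O(1)}\lambda$-Lipschitz map $P_k \to \HH$ which reads a $(k+1)^2$-strip at scale $\lambda/k^2$ on the boundary of each hole.
\end{lemma}

\begin{proof}
  Join the bottom side of $Q$ to the lower left corner of each hole by disjoint slits. To do so, place $m$ equally spaced vertical tracks in the left margin of each column, with higher holes assigned to tracks further left. Each slit runs up its track and then turns right to its hole. Number the slits, and their holes, from right to left along the bottom of $Q$.

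  If $w$ is the given strip, use Lemma \ref{lem:strips} to write $w^{(n)} = \prod_{i=1}^{m^2} u_i w_i u_i^{-1}$. Label $\partial Q$ by $w^{(n)}$, the $i$th slit by $u_i$, and the boundary of the $i$th hole by $w_i$. Cutting $P_k$ along the slits gives a disc $\Delta$, whose boundary word is
  \[
    \big( u_{m^2} w_{m^2}^{-1} u_{m^2}^{-1} \big) \cdots \big( u_1 w_1^{-1} u_1^{-1} \big)\, w^{(n)} .
  \]
  This is trivial in the free group. The labels therefore define a map from $\partial\Delta$ to the Cayley graph of the free group, which is a simplicial tree with unit edges.

  Give $\Delta$ its intrinsic metric. It is made of squares from a grid of mesh $k^{-O(1)}$, and its boundary has length $k^{O(1)}$. So distance along $\partial\Delta$ is at most $k^{O(1)}$ times distance in $\Delta$. As all the labels have length $k^{O(1)}$, the boundary map is $k^{O(1)}$-Lipschitz. Lipschitz maps into a complete geodesic tree extend with the same constant, because such trees are hyperconvex \cite{kirk}. We extend the map to $\Delta$.

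  Now map the Cayley graph to $\HH$ by tracing words at scale $\lambda/k^2$ from the given starting point. Each $w_i$ traces a closed path, so the values on the two sides of each slit agree, and we obtain a map on $P_k$. It has the stated Lipschitz constant, since the intrinsic and Euclidean metrics of $P_k$ are comparable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
  Put $k_j = j + 10$ and
  \[
    s_0 = 1, \qquad s_{j+1} = s_j / k_j^3, \qquad \lambda_j = s_j^{2/3} ,
  \]
  so that $\lambda_{j+1} = \lambda_j / k_j^2$. Let $Q$ be the only square of generation $0$, and let $F$ read $[a,c]$ at scale $1$ on $\partial Q$. Inductively, each square of generation $j$ has side $s_j$, and $F$ reads a $k_j^2$-strip at scale $\lambda_j$ on its boundary. Extend $F$ over a scaled copy of $P_{k_j}$ by Lemma \ref{lem:holes}, and take the holes as the squares of generation $j+1$.

  On this copy of $P_{k_j}$ the Lipschitz constant is at most $k_j^B \lambda_j / s_j = k_j^B s_j^{-1/3}$, for an absolute constant $B$. The oscillation of $F$ within a square of generation $j$ is therefore
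  \[
    O\Big( \sum_{i \ge j} k_i^B \lambda_i \Big) = O\big( k_j^B \lambda_j \big) .
  \]
  This tends to zero, so $F$ extends continuously to the remaining Cantor set.

  Let $p,p' \in Q$ be at distance $t$, where $s_{j+1} \le t < s_j$. If either point lies in a square of generation $j+1$, move it to the boundary of that square. This moves the point by $O(t)$ and its image by $O(k_j^B \lambda_{j+1})$. The resulting points can be joined by a path of length $O(t)$ avoiding the open squares of generation $j+1$, along which $F$ is $k_j^B s_j^{-1/3}$-Lipschitz. Hence
  \[
    d(F(p),F(p')) \ll k_j^B \big( s_{j+1}^{2/3} + t s_j^{-1/3} \big) \ll k_j^B\, t^{2/3} .
  \]
  Since $t < s_j \le 2^{-j}$, we have $k_j \ll \log(e + 1/t)$. The case $t \ge 1$ is trivial, so $F$ is $\omega_B$-continuous.

  Suppose that $F = \bar F \circ \psi$ factored through a tree. Then $\psi(\partial Q)$ would be a subtree, and hence contractible. So the planar loop $f|_{\partial Q}$ would be null-homotopic in its own image. But this loop traces $aca^{-1}c^{-1}$, and has winding number $1$ about the point $(3/2,1/2)$. This contradiction finishes the proof.
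\end{proof}

\end{document}
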